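\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ker}{Ker}
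\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The cubic Szeg\H{o} equation on the line]{The inverse spectral transform and soliton resolution for the cubic Szeg\H{o} equation on the line: arbitrary multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the long time behavior of every finite energy solution of the cubic Szeg\H{o} equation on the real line. G\'erard and Grellier recently did this when the singular values of the associated Hankel operator are simple.

In general a solution splits into traveling solitons and breathers, which carry all the mass, and bubbles, which approach fixed points of the line and shrink like $|t|^{-2+o(1)}$. If the singular values are summable, each bubble is a M\"obius image of an explicit soliton or breather. The summability condition is sharp.

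The main tool is a bijective spectral map for all compact Hankel operators on the half-line with square integrable kernel function. Such a map was known for operators of finite rank. To invert it we adapt the dynamical system approach of Liang and Treil: the spectral data generate a semigroup of contractions, and compactness makes this semigroup asymptotically stable.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Notation}

\begin{itemize}
\item[$L^2$] the space $L^2(0,\infty)$; $S_\xi$ is the right shift by $\xi\ge0$ in it;
\item[$\check f$] the function $\check f(z)=\int_0^\infty f(\xi)e^{iz\xi}\dd\xi$ in the upper half-plane $\C_+$; thus $\|\check f\|_{L^2(\R)}^2=2\pi\|f\|^2$ and $|\check f(z)|^2\le \|f\|^2/(2\im z)$;
\item[$L^2_+$] the Hardy space $\{\check f:f\in L^2\}$; $\Pi$ is the orthogonal projection of $L^2(\R)$ onto it;
\item[$H^\nu_+$] the intersection of $L^2_+$ with the Sobolev space $H^\nu(\R)$;
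\item[$\cD$] the Dirichlet space of analytic functions in $\C_+$ modulo constants, with the norm $\|W\|_\cD^2=\frac1\pi\int_{\C_+}|W'|^2\dd^2z$; up to a constant factor this is the $\dot H^{1/2}$ norm.
\end{itemize}
Inner products are linear in the first argument, and $fg^*$ is the operator $h\mapsto\la h,g\ra f$.

\section{Introduction}

\subsection{The cubic Szeg\H{o} equation on the line}
The cubic Szeg\H{o} equation
\begin{equation}\label{e:Szego}
i\partial_tu=\Pi(|u|^2u),\qquad u(0)=u_0,
\end{equation}
is a model of Hamiltonian evolution without dispersion. P.~G\'erard and S.~Grellier \cite{GG10} introduced it on the circle and found that it has a Hankel operator as a Lax operator. They later integrated it by solving an inverse spectral problem for all compact Hankel operators \cite{GG17}.

We study \eqref{e:Szego} on the real line. O.~Pocovnicu \cite{Po1} proved that it is globally well-posed in the energy space $H^{1/2}_+$, and that its traveling waves are the \emph{solitons}
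\begin{equation}\label{e:soliton}
v(t,x)=\frac{i\sigma e^{-i|\sigma|^2t}}{\alpha x+\beta-|\sigma|^2t+i/2},\qquad \sigma\in\C\setminus\{0\},\quad\alpha>0,\quad\beta\in\R.
\end{equation}
She showed in \cite{Po2} that a generic rational solution splits into solitons as $t\to\pm\infty$. She also found a rational solution, with a double singular value, whose high Sobolev norms tend to infinity. G\'erard and A.~Pushnitski solved the inverse spectral problem for rational $u$ \cite{GP1}, and found an explicit formula for the flow \cite{GP2}.

Recently G\'erard and Grellier \cite{GG26} proved that a solution in $H^{1/2}_+$ splits into solitons and breathers, provided that the non-zero singular values of its Hankel operator are simple. They left multiple singular values aside because of the growth and instability these produce.

As far as we know, two problems have thus remained open: the inverse spectral problem on the line beyond finite rank, and the long time behavior for arbitrary data in the energy space. This paper treats both.

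\subsection{Results and method}
Theorem \ref{t:ISP} parametrizes all $u\in L^2_+$ with compact Hankel operator by sequences $(\sigma_k,M_k)$. Here $|\sigma_k|$ are the distinct singular values, and $M_k$ are rational Herglotz functions whose degrees are the multiplicities. The flow rotates $\sigma_k$ and subtracts $|\sigma_k|^2t$ from $M_k$.

Theorem \ref{t:main} reads off the asymptotics of any finite energy solution from the poles of the functions $M_k$. The poles at infinity give solitons and breathers. A finite pole $a$ gives a bubble that converges to $a$ and has width $|t|^{-2+o(1)}$. There is no radiation.

The idea for the inverse problem comes from Z.~Liang and S.~Treil \cite{LT}, who treat Hankel matrices and build on \cite{MPT}. One constructs from the spectral data a contraction with defect of rank one. It is a part of the backward shift as soon as it is asymptotically stable, and stability follows when a compact operator intertwines it with a weakly stable contraction. On the line the contraction becomes a semigroup. The new difficulty is that the data prescribe its unbounded generator only on finite sums of eigenvectors.

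\section{Preliminaries}

\subsection{Hankel operators on the half-line}
For $u=\check p\in L^2_+$ define the conjugate-linear Hankel operator $\Gamma=\Gamma_u$ by
\begin{equation}\label{e:Hankel}
(\Gamma f)(\xi)=\int_0^\infty p(\xi+\eta)\overline{f(\eta)}\dd\eta=\la S_\xi^*p,f\ra .
\end{equation}
This is the operator $F\mapsto\Pi(u\overline F)$ written on the Fourier side. Let $\cX$ be the set of $u\in L^2_+$ for which $\Gamma$ is a compact operator in $L^2$. For such $u$
\begin{equation}\label{e:sym}
\la\Gamma f,g\ra=\la\Gamma g,f\ra ,
\end{equation}
and $S_\xi^*\Gamma=\Gamma S_\xi$. The operator $\Gamma^2$ is linear and non-negative, and the square roots of its eigenvalues are the singular values of $\Gamma$.

Every $W\in\cD$ satisfies $W'(z)=i\int_0^\infty\xi w(\xi)e^{iz\xi}\dd\xi$ for a unique $w$ with $\int_0^\infty\xi|w|^2\dd\xi=\|W\|_\cD^2$. The Hankel operator $\Gamma_W$ with kernel $w(\xi+\eta)$ has Hilbert--Schmidt norm $\|W\|_\cD$. In particular $H^{1/2}_+\subset\cX$.

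We use this to identify $\cD$ with the subspace of $L^2((0,\infty)^2)$ formed by the functions of $\xi+\eta$. The orthogonal projection $\cP$ onto this subspace averages over the segments $\xi+\eta=\mathrm{const}$. Hence $(\cP(f\otimes f))'=i\check f^{\,2}$, and $\|\cP\|=1$ gives Carleman's inequality
\begin{equation}\label{e:Carleman}
\int_{\C_+}|\check f|^4\dd^2z\le\pi\|f\|^4 .
\end{equation}

We need three classical facts, see \cite{Pe}. First, $\|\Gamma_W\|\le\sup|W|$. Second, a bounded Hankel operator has rank $n$ if and only if it equals $\Gamma_W$ for a rational $W$ of degree $n$ with all poles in the open lower half-plane (Kronecker). Third, the distance in operator norm from a Hankel operator to the Hankel operators of rank at most $n$ equals its $(n+1)$-st singular value (Adamyan--Arov--Krein).

\subsection{Rational Herglotz functions}\label{s:Herglotz}
Let $\cM$ be the set of functions
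\[
M(z)=\alpha_\infty z+\beta+\sum_a\frac{\alpha_a}{a-z},
\]
where $a$ runs over a finite, possibly empty, subset of $\R$, $\beta\in\R$, and $\alpha_\infty,\alpha_a>0$. We count $\infty$ among the poles, so $\deg M$ is the number of poles. Between consecutive poles $M$ increases from $-\infty$ to $+\infty$, and
\[
-\frac1{M(z)}=\sum_{x:\,M(x)=0}\frac{1}{M'(x)(x-z)} .
\]
Therefore the formula
\begin{equation}\label{e:M}
-1/M(z)=\la(A-z)^{-1}q,q\ra
\end{equation}
gives a bijection between $\cM$ and the unitary equivalence classes of pairs $(A,q)$, where $A=A^*$ acts in a non-zero finite-dimensional space $E$ and $q$ is cyclic for $A$. We have $\dim E=\deg M$ and $\|q\|^2=1/\alpha_\infty$. The space $E$ has an orthonormal basis $\{e_x\}$, indexed by the zeros of $M$, such that
\begin{equation}\label{e:basis}
Ae_x=xe_x,\qquad\la e_x,q\ra=M'(x)^{-1/2}.
\end{equation}
By the resolvent identity, replacing $A$ with $A+\tau qq^*$ replaces $M$ with $M-\tau$.

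\subsection{Semigroups of contractions}\label{s:semigroups}
A closed densely defined operator $B$ with $\re\la Bf,f\ra\le0$ generates a semigroup of contractions $T_\xi$ if and only if $\Ker(I-B^*)=\{0\}$ (Lumer--Phillips). In this case $B$ has no proper dissipative extension.

Every such semigroup is the orthogonal sum of a unitary part and a completely non-unitary part. The latter has a unitary dilation with absolutely continuous spectrum, so it tends to $0$ weakly as $\xi\to\infty$, and so does its adjoint; see \cite[Sections II.6, III.8]{SNF}. The semigroup is \emph{asymptotically stable} if $\|T_\xi f\|\to0$ for all $f$.

\subsection{The flow}
We use the following result of \cite{GP2}, stated in our normalization.

\begin{thm}\label{t:GP}
For each $t$ the flow map of \eqref{e:Szego} extends continuously from $H^{1/2}_+$ to $L^2_+$. If $u_0=\check p$ is rational, then
\[
u(t,z)=-i\Bigl[\bigl(i\partial_\xi+L(t)-z\bigr)^{-1}p^t\Bigr](0),\qquad z\in\C_+,
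\]
where $p^t=e^{-it\Gamma_{u_0}^2}p$, $L(t)=\int_0^tp^\tau(p^\tau)^*\dd\tau$, and $\partial_\xi$ has domain $H^1(0,\infty)$.
\end{thm}

The formula is proved in \cite{GP2} for general data, but we need only the rational case.

\section{Spectral data for Hankel operators on the half-line}\label{s:direct}

Let $u=\check p\in\cX$. Let $s_1>s_2>\dots>0$ be the distinct non-zero singular values of $\Gamma$, and let $P_k$ be the orthogonal projection onto $E_k=\Ker(\Gamma^2-s_k^2)$. Put $p_k=P_kp$.

The space $\cK=\bigoplus E_k=\overline{\Ran}\,\Gamma$ is invariant for $S_\xi^*$. It contains $p$, because $\Gamma f=0$ implies $\la p,f\ra=(\Gamma f)(0)=0$.

For $f\in H^1(0,\infty)$ write $Bf=f'$ and $Cf=f(0)$. Then $\Gamma f\in H^1(0,\infty)$, and for $f,g\in H^1(0,\infty)$
\begin{align}
\la Bf,g\ra+\la f,Bg\ra&=-Cf\,\overline{Cg},\label{e:I}\\
B\Gamma f+\Gamma Bf&=-\overline{Cf}\,p,\label{e:II}\\
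C\Gamma f&=\la p,f\ra.\label{e:III}
\end{align}
To get \eqref{e:II}, differentiate $(\Gamma f)(\xi)=\int_\xi^\infty p(r)\overline{f(r-\xi)}\dd r$ in the sense of distributions.

By \eqref{e:II} the operator $\Gamma^2$ is compact in $H^1(0,\infty)$ as well. Writing $P_k$ as a contour integral of the resolvent, we see that it preserves $H^1(0,\infty)$. This space is dense in $L^2$ and $\dim E_k<\infty$, so $E_k\subset H^1(0,\infty)$.

We can therefore define $q_k\in E_k$ by $Cf=\la f,q_k\ra$, $f\in E_k$, and put $B_{jk}=P_jB|_{E_k}$. By \eqref{e:I},
\[
B_{kk}=-iA_k-\tfrac12q_kq_k^*,\qquad A_k=A_k^* .
\]
For non-zero complex numbers $\sigma_k$ with distinct moduli set
\begin{equation}\label{e:b}
b_{jk}=b_{kj}=\frac{\bar\sigma_j-\bar\sigma_k}{|\sigma_j|^2-|\sigma_k|^2}\quad(j\ne k),\qquad b_{kk}=\frac1{2\sigma_k}.
\end{equation}
Then $|b_{jk}|\le\bigl||\sigma_j|-|\sigma_k|\bigr|^{-1}$ for $j\ne k$, and for all $j,k$
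\begin{equation}\label{e:b-id}
\sigma_jb_{jk}+\overline{\sigma_kb_{jk}}=1 .
\end{equation}

\begin{prop}\label{p:direct}
We have $p_k=\sigma_kq_k$ with $|\sigma_k|=s_k$, and
\begin{equation}\label{e:B}
Bf=-iA_kf-\la f,q_k\ra\sum_jb_{jk}p_j,\qquad f\in E_k.
\end{equation}
The vector $q_k$ is cyclic for $A_k$, and the basis \eqref{e:basis} of $E_k$ satisfies $\Gamma e_x=\sigma_ke_x$.
\end{prop}

\begin{proof}
By \eqref{e:sym} and \eqref{e:III}, $\Gamma q_k=p_k$, and so $\Gamma p_k=s_k^2q_k$. Applying \eqref{e:II} twice gives
\[
B\Gamma^2f-\Gamma^2Bf=(Cf)\,\Gamma p-\la f,p\ra p .
\]
In terms of blocks,
\begin{equation}\label{e:blocks}
(s_k^2-s_j^2)B_{jk}=s_j^2q_jq_k^*-p_jp_k^* .
\end{equation}
For $j=k$ this says that $p_k=\sigma_kq_k$ for some $\sigma_k$ of modulus $s_k$. For $j\neq k$ it then says that $B_{jk}=-b_{jk}p_jq_k^*$. Since $BE_k\subset\cK$, we get \eqref{e:B}.

If $q_k$ were not cyclic, $A_k$ would have an eigenvector $f\perp q_k$. Then $f'=-ixf$ with $x\in\R$ by \eqref{e:B}, which is impossible for a non-zero $f\in L^2$.

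Finally, apply $P_k$ to \eqref{e:II} with $f\in E_k$. The rank one terms cancel, and we are left with $A_k\Gamma f=\Gamma A_kf$. So $\Gamma e_x$ is a multiple of $e_x$. The coordinates of $q_k$ in this basis are positive, and $\Gamma q_k=\sigma_kq_k$. Hence $\Gamma e_x=\sigma_ke_x$.
\end{proof}

\begin{defin}
The \emph{spectral data} of $u$ is the sequence $(\sigma_k,M_k)_k$, where $M_k\in\cM$ corresponds to $(A_k,q_k)$ by \eqref{e:M}. We denote by $\alpha_{k,a}$ the coefficient of $M_k$ at its pole $a\in\R\cup\{\infty\}$.
\end{defin}

Put $u_k=\check p_k$, so that $u=\sum u_k$, and define
\[
G_k=1-\sum_jb_{jk}u_j\ \in\ 1+L^2_+ .
\]
Integration by parts shows that $((B+iz)f)^\vee(z)=-Cf$. Apply this to $(A_k-z)^{-1}f$ and use \eqref{e:B}. The result is
\[
\check f(z)=-i\,G_k(z)\,\la(A_k-z)^{-1}f,q_k\ra,\qquad f\in E_k,\quad z\in\C_+ .
\]
The choices $f=p_k$ and $f=e_x$ give two identities that we will use often:
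\begin{align}
M_ku_k&=i\sigma_kG_k=i\sigma_k-i\sum_j\sigma_kb_{kj}u_j,\label{e:system}\\
\check e_x(z)&=\frac{i\,G_k(z)}{M_k'(x)^{1/2}\,(z-x)} .\label{e:eigenfunction}
\end{align}

\section{The inverse spectral problem}

\subsection{Setup}
A finite (possibly empty) or infinite sequence $(\sigma_k,M_k)$ in $(\C\setminus\{0\})\times\cM$ is \emph{admissible} if
\begin{enumerate}
\item the numbers $s_k=|\sigma_k|$ strictly decrease, and tend to $0$ when the sequence is infinite;
\item $\sum_ks_k^2/\alpha_{k,\infty}<\infty$.
\end{enumerate}
The spectral data of any $u\in\cX$ is admissible, since $\|p_k\|^2=s_k^2/\alpha_{k,\infty}$.

Let $\sigma\in(\C\setminus\{0\})^n$ have entries of distinct moduli, and let $m\in\C_+^n$. With $\one=(1,\dots,1)$, define
\begin{equation}\label{e:Phi}
Y=\diag(m)+i(\sigma_jb_{jk})_{j,k=1}^n,\qquad\Phi(\sigma;m)=i\la Y^{-1}\sigma,\one\ra .
\end{equation}
For $n=0$ put $\Phi=0$. The following elementary lemma is proved in the Appendix. A subscript $I$ means restriction to the set of indices $I$.

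\begin{lm}\label{l:Phi}\
\begin{enumerate}
\item The matrix $Y$ is invertible, and $\|Y^{-1}\|\le1/\min_k\im m_k$.
\item Let $\sigma$ and $m$ vary so that the moduli $|\sigma_k|$ are fixed, $m_k\to\infty$ for $k\notin I$, and the inverse of the block $Y_I$ stays bounded. Then $\Phi(\sigma;m)-\Phi(\sigma_I;m_I)\to0$.
\item Deleting the last index changes $\Phi(\sigma;m)$ by at most $2|\sigma_n|$.
\end{enumerate}
\end{lm}

By (iii), $\Phi$ extends as a uniform limit to infinite sequences with $\sum|\sigma_k|<\infty$.

\subsection{Results}

\begin{thm}\label{t:ISP}
The map taking $u$ to its spectral data is a bijection of $\cX$ onto the set of admissible sequences. We have
\begin{equation}\label{e:norms}
\|u\|_{L^2(\R)}^2=2\pi\sum_k\frac{s_k^2}{\alpha_{k,\infty}},\qquad\|u\|_\cD^2=\sum_ks_k^2\deg M_k ,
\end{equation}
so $u\in H^{1/2}_+$ exactly when the second sum is finite. The function with data $(\sigma_k,M_k)_{k\le N}$ is
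\begin{equation}\label{e:uN}
u^N(z)=\Phi\bigl(\sigma_1,\dots,\sigma_N;M_1(z),\dots,M_N(z)\bigr),
\end{equation}
and $u^N\to u$ in $L^2_+$.
\end{thm}

\begin{thm}\label{t:flow}
If $u_0\in\cX$ has spectral data $(\sigma_k,M_k)$, then $u(t)\in\cX$, and its spectral data is
\[
\bigl(\sigma_k(t),\,M_k-s_k^2t\bigr),\qquad\sigma_k(t)=e^{-is_k^2t}\sigma_k .
\]
\end{thm}

\subsection{Proofs}

\subsubsection{The model}
Given an admissible sequence, take $(E_k,A_k,q_k)$ corresponding to $M_k$. Put
\[
\cK=\bigoplus_kE_k,\qquad p_k=\sigma_kq_k,\qquad p=\sum_kp_k\in\cK .
\]
Let $\Gamma$ be the conjugate-linear operator in $\cK$ such that $\Gamma e_x=\sigma_ke_x$ on the basis \eqref{e:basis} of $E_k$. It is compact and injective, has dense range, and satisfies \eqref{e:sym}. It commutes with $A_k$, and $\Gamma q_k=p_k$.

Let $\cK_0$ be the algebraic sum of the spaces $E_k$. On $\cK_0$ define $B$ by \eqref{e:B}, and put $Cf=\sum_k\la f,q_k\ra$. The series in \eqref{e:B} converges because $\sup_j|b_{jk}|<\infty$.

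Identities \eqref{e:I} and \eqref{e:II} hold on $\cK_0$. The first is a restatement of \eqref{e:b-id}. For the second, note that for $f\in E_k$
\[
B\Gamma f+\Gamma Bf=-\la q_k,f\ra\sum_j\bigl(\sigma_kb_{jk}+\overline{\sigma_jb_{jk}}\bigr)p_j=-\overline{Cf}\,p .
\]

\subsubsection{The generator}
In general $\cK_0$ is not contained in $\Dom B^*$. Still, a Lyapunov identity holds on all of $\Dom B^*$. This is the main point of the proof.

\begin{lm}\label{l:Lyapunov}
For every $g\in\Dom B^*$ we have $2\re\la\Gamma^2g,B^*g\ra=-|\la g,p\ra|^2$.
\end{lm}

\begin{proof}
Let $g_k$ be the component of $g$ in $E_k$, and let $h_k=\la g,p_k\ra$. Then
\[
\sum_k|h_k|\le\sum_k\|g_k\|\,\|p_k\|<\infty .
\]
Put $\lambda_k=s_k^2$ and $\chi_k=(1-\eps/\lambda_k)_+$ for $\eps>0$. The vector $f_\eps=\sum_k\lambda_k\chi_kg_k$ lies in $\cK_0$, and $f_\eps\to\Gamma^2g$ as $\eps\to0$.

The operators $A_k$ contribute nothing to $\re\la Bf_\eps,g\ra$, and $\la g,q_k\ra=h_k/\bar\sigma_k$. So \eqref{e:B} gives
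\[
2\re\la f_\eps,B^*g\ra=2\re\la Bf_\eps,g\ra=-\sum_{j,k}N_{jk}h_k\bar h_j,\qquad N_{jk}=\chi_k\sigma_kb_{jk}+\chi_j\overline{\sigma_jb_{jk}} .
\]
Here $N_{kk}=\chi_k$, and for $j\ne k$
\[
N_{jk}=\frac{(\lambda_j-\eps)_+-(\lambda_k-\eps)_+}{\lambda_j-\lambda_k}-\bar\sigma_j\sigma_k\frac{\chi_j-\chi_k}{\lambda_j-\lambda_k}.
\]
Since
\[
|\chi_j-\chi_k|\le\Bigl|\log\frac{\lambda_j}{\lambda_k}\Bigr|\le\frac{|\lambda_j-\lambda_k|}{s_js_k},
\]
we have $|N_{jk}|\le2$. By \eqref{e:b-id}, $N_{jk}\to1$ as $\eps\to0$. Dominated convergence completes the proof.
\end{proof}

If $B^*g=g$, the lemma gives $2\|\Gamma g\|^2\le0$, so $g=0$. By \eqref{e:I} the operator $B$ is dissipative. Hence its closure, which we again denote by $B$, generates a semigroup of contractions $T_\xi$. By \eqref{e:I} the functional $C$ is continuous in the graph norm, so $C$ and \eqref{e:I} extend to $\Dom B$.

\begin{lm}\label{l:intertwine}
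If $g\in\Dom B^*$, then $\Gamma g\in\Dom B$, $B\Gamma g=\Gamma B^*g$ and $C\Gamma g=\la p,g\ra$. Consequently
\begin{equation}\label{e:intertwine}
T_\xi\Gamma=\Gamma T_\xi^*,\qquad\xi\ge0 .
\end{equation}
\end{lm}

\begin{proof}
Put $v=\Gamma g$, $w=\Gamma B^*g$ and $d=\la p,g\ra$. Lemma \ref{l:Lyapunov} says that $2\re\la w,v\ra=-|d|^2$. Pairing \eqref{e:II} with $g$ and using \eqref{e:sym}, we get
\[
\la w,f\ra+\la v,Bf\ra=-d\,\overline{Cf}
\]
for $f\in\cK_0$, and hence for $f\in\Dom B$. Together with \eqref{e:I} these two identities give
\[
2\re\la w-Bf,v-f\ra=-|d-Cf|^2,\qquad f\in\Dom B .
\]
Choose $f$ with $f-Bf=v-w$. The left side is then $2\|v-f\|^2$. So $v=f$, $w=Bf$ and $d=Cf$.

It follows that $\xi\mapsto\Gamma T_\xi^*g$ is a classical solution of $x'=Bx$. This proves \eqref{e:intertwine} on the dense set $\Dom B^*$.
\end{proof}

\subsubsection{Asymptotic stability}
Here we follow the scheme of \cite{LT}.

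\begin{lm}\label{l:stable}
The semigroup $T_\xi$ is asymptotically stable.
\end{lm}

\begin{proof}
Let $\cK=\cK_{\mathrm u}\oplus\cK_{\mathrm c}$ be the splitting into the unitary and the completely non-unitary parts. For $g\in\cK_{\mathrm c}$ we have $T_\xi^*g\to0$ weakly. Since $\Gamma$ is compact, \eqref{e:intertwine} gives
\begin{equation}\label{e:decay}
\|T_\xi\Gamma g\|\to0,\qquad g\in\cK_{\mathrm c}.
\end{equation}
So $\Gamma\cK_{\mathrm c}\subset\cK_{\mathrm c}$, and $\cK_{\mathrm u}$ reduces $\Gamma^2$.

Suppose that $\cK_{\mathrm u}\ne\{0\}$. Then $F=\cK_{\mathrm u}\cap E_k\ne\{0\}$ for some $k$. For $f\in F$ the norm $\|T_\xi f\|$ is constant, so $\la f,q_k\ra=Cf=0$ by \eqref{e:I}. By \eqref{e:B}, $A_kf=iBf\in\cK_{\mathrm u}$. Thus $F$ is invariant for $A_k$ and orthogonal to the cyclic vector $q_k$, a contradiction.

Hence \eqref{e:decay} holds for all $g\in\cK$. It remains to recall that $\Ran\Gamma$ is dense.
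\end{proof}

\subsubsection{Existence}
For $f\in\Dom B$ put $(\cV f)(\xi)=CT_\xi f$. By \eqref{e:I},
\[
\int_0^\tau|CT_\xi f|^2\dd\xi=\|f\|^2-\|T_\tau f\|^2 .
\]
By Lemma \ref{l:stable}, $\cV$ extends to an isometry $\cK\to L^2$. Clearly $\cV T_\xi=S_\xi^*\cV$. So for $f\in\Dom B$ we have $(\cV f)'=\cV Bf$ and $(\cV f)(0)=Cf$.

By Lemma \ref{l:intertwine}, $(\cV\Gamma g)(\xi)=C\Gamma T_\xi^*g=\la T_\xi p,g\ra$ for $g\in\Dom B^*$. By continuity the outer terms agree for all $g\in\cK$. Put $u=(\cV p)^\vee$. For $f\in L^2$ we get
\[
(\Gamma_uf)(\xi)=\la S_\xi^*\cV p,f\ra=\la T_\xi p,\cV^*f\ra=(\cV\Gamma\cV^*f)(\xi).
\]
Thus $u\in\cX$, and $\cV$ carries the objects $\Gamma$, $B$, $C$, $p$ of the model to those of Section \ref{s:direct}. So $u$ has the prescribed spectral data.

\subsubsection{Uniqueness and the formula for $u$}
Let $u=\check p\in\cX$. Proposition \ref{p:direct} identifies $\overline{\Ran}\,\Gamma_u$ with the model space of its spectral data. The generator of $S_\xi^*$ on this space is a closed dissipative extension of $B|_{\cK_0}$, so it equals the generator $B$ of the model. Hence $T_\xi=S_\xi^*$ on $\cK$, and $\cV$ is the inclusion $\cK\subset L^2$. Therefore $u$ is the function constructed above from its data.

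The first formula in \eqref{e:norms} is $\|p\|^2=\sum\|p_k\|^2$, and the second computes the trace of $\Gamma^2$. For finite data, \eqref{e:system} reads $Y(u_k(z))_k=i\sigma$ with $m_k=M_k(z)$. This proves \eqref{e:uN}.

Let $P^N=P_1+\dots+P_N$. The model of the truncated data is the compression of the full model to $\Ran P^N$. Let $\cV^N$ be its isometry, and fix $z\in\C_+$. For $f\in\cK_0$ and large $N$, the functionals
\[
g\mapsto(\cV^NP^Ng)^\vee(z)\qquad\text{and}\qquad g\mapsto(\cV g)^\vee(z)
\]
take the same value $-Cf$ at $g=(B+iz)f$. They are uniformly bounded, and $(B+iz)\cK_0$ is dense because $\cK_0$ is a core for $B$. So the first converges to the second at every $g$. For $g=p$ we get $u^N(z)\to u(z)$. The norms converge by \eqref{e:norms}, so $u^N\to u$ in $L^2_+$. Theorem \ref{t:ISP} is proved.\hfill\qed

\subsubsection{Proof of Theorem \ref{t:flow}}
First let the data be finite, so that $u_0$ is rational. By Section \ref{s:Herglotz}, the model of the sequence $(\sigma_k(t),M_k-s_k^2t)$ can be realized in the same space $\cK\subset L^2$, with the same $q_k$ and with $A_k+tp_kp_k^*$ in place of $A_k$. Its distinguished vector is $p^t=e^{-it\Gamma^2}p$.

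By \eqref{e:blocks} its generator $B^t$ satisfies $\partial_tB^t_{jk}=-ip_j^t(p_k^t)^*$ for $j\ne k$. The same is clear for $j=k$. So $iB^t=i\partial_\xi+L(t)$ on $\cK$. The function with these data is $-C(B^t+iz)^{-1}p^t$, which equals $u(t,z)$ by Theorem \ref{t:GP}.

For infinite data, apply this to the truncations $u_0^N$. Then let $N\to\infty$, using Theorem \ref{t:ISP} and the continuity of the flow in $L^2_+$.\hfill\qed

\section{Long time behavior}

\subsection{Setup}
Let $u_0\in H^{1/2}_+$ have spectral data $(\sigma_k,M_k)$. Consider the automorphisms of $\C_+$
\[
\phi_\infty(z)=z,\qquad\phi_a(z)=\frac1{a-z}\quad(a\in\R).
\]
Near a pole $a$ of $M_k$ we have
\begin{equation}\label{e:Laurent}
M_k=\alpha_{k,a}\phi_a+\beta_{k,a}+O(1/|\phi_a|),\qquad\beta_{k,a}\in\R .
\end{equation}
A \emph{cluster} is a pair $\gamma=(a,c)$, with $a\in\R\cup\{\infty\}$ and $c>0$, such that the set
\[
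I_\gamma=\{k:\ a\text{ is a pole of }M_k\text{ and }s_k^2/\alpha_{k,a}=c\}
\]
is not empty. Its \emph{energy} is $\cE_\gamma=\sum_{k\in I_\gamma}s_k^2$. By \eqref{e:norms}, $\sum_\gamma\cE_\gamma=\|u_0\|_\cD^2$.

We call $\gamma$ \emph{traveling} if $a=\infty$, and \emph{concentrating} otherwise. For a traveling cluster the set $I_\gamma$ is finite, by admissibility. Concentrating clusters exist exactly when some $s_k$ is multiple.

If $I_\gamma$ is finite, or if $\sum s_k<\infty$, define
\[
U_\gamma(t,y)=\Phi\Bigl(\bigl(\sigma_k(t)\bigr)_{k\in I_\gamma};\bigl(\alpha_{k,a}(y-ct)+\beta_{k,a}\bigr)_{k\in I_\gamma}\Bigr).
\]
For finite $I_\gamma$ this is a rational solution of \eqref{e:Szego}, by Theorem \ref{t:flow}. It moves with speed $c$ and is quasi-periodic in the moving frame. It is a soliton if $I_\gamma$ has one element, and is called a \emph{breather} otherwise.

The position and the scale of a cluster are
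\[
x_\gamma=ct,\quad\delta_\gamma=1\quad(a=\infty);\qquad x_\gamma=a-\frac1{ct},\quad\delta_\gamma=\frac1{t^2}\quad(a\in\R).
\]
For $\eps>0$ put
\[
Q_\gamma^\eps(t)=\{z\in\C_+:\ |z-x_\gamma|<\delta_\gamma|t|^\eps,\ \ \im z>|t|^{-2-\eps}\}.
\]
Unless stated otherwise, limits are taken as $t\to\pm\infty$.

\subsection{Results}

\begin{thm}\label{t:main}
Let $u_0\in H^{1/2}_+$ be arbitrary. For each cluster $\gamma$ there are functions $W_\gamma(t)\in\cD$, defined for large $|t|$, with the following properties.
\begin{enumerate}
\item For every finite set $\cG$ of clusters,
\[
\Bigl\|u(t)-\sum_{\gamma\in\cG}W_\gamma(t)\Bigr\|_\cD^2\longrightarrow\sum_{\gamma\notin\cG}\cE_\gamma .
\]
\item If $\gamma$ is traveling, then $W_\gamma=U_\gamma$. For every finite set $\cG$ of traveling clusters,
\[
\Bigl\|u(t)-\sum_{\gamma\in\cG}U_\gamma(t)\Bigr\|_{L^2(\R)}^2\longrightarrow\sum_{\gamma\notin\cG,\ \gamma\text{ traveling}}\|U_\gamma(0)\|_{L^2(\R)}^2 .
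\]
\item If $\gamma$ is concentrating, then the singular values of $\Gamma_{W_\gamma(t)}$ converge in $\ell^2$ to $(s_k)_{k\in I_\gamma}$, and
\begin{equation}\label{e:conc}
\int_{\C_+\setminus Q_\gamma^\eps(t)}|\partial_zW_\gamma(t,z)|^2\dd^2z\to0\qquad\text{for every }\eps>0 .
\end{equation}
If $I_\gamma$ has $n<\infty$ elements, then $W_\gamma(t)$ is rational of degree $n$. If $I_\gamma=\{k\}$, it is a soliton profile,
\[
W_\gamma(t,z)=\frac{2s_k\,\omega(t)\im\zeta(t)}{z-\overline{\zeta(t)}},\qquad|\omega(t)|=1,
\]
and for every $\eps>0$ we have $\zeta(t)\in Q_\gamma^\eps(t)$ when $|t|$ is large.
\item If $\sum_ks_k<\infty$, then for every concentrating cluster $\gamma=(a,c)$ one can take
\[
W_\gamma(t,z)=U_\gamma\Bigl(t,\frac1{a-z}\Bigr).
\]
\end{enumerate}
\end{thm}

The hypothesis in (iv) cannot be replaced by any weaker condition on $(s_k)$.

\begin{prop}\label{p:sharp}
Let $(s_k)\in\ell^2\setminus\ell^1$ be positive and strictly decreasing. There is $u_0\in H^{1/2}_+$ with these singular values, $s_1$ double and the others simple, such that its only concentrating cluster $\gamma=(a,c)$ satisfies $\la u(t_n),U_\gamma(t_n)\circ\phi_a\ra_\cD\to0$ for some $t_n\to+\infty$.
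\end{prop}

\begin{cor}\label{c:growth}
Let $u_0\in H^\nu_+$, $\nu>1/2$, have a multiple non-zero singular value. Then for every $\eps>0$ we have $\|u(t)\|_{H^\nu}\ge|t|^{2\nu-1-\eps}$ for large $|t|$. If $\sum s_k<\infty$, then $\|u(t)\|_{H^\nu}\gtrsim|t|^{2\nu-1}$.
\end{cor}

\begin{cor}\label{c:wave}
Let $v_k$ be solitons \eqref{e:soliton} with parameters $(\sigma_k,\alpha_k,\beta_k)$. Assume that $|\sigma_k|$ strictly decrease, the speeds $|\sigma_k|^2/\alpha_k$ are distinct, and $\sum_k\|v_k(0)\|_{H^{1/2}}^2<\infty$. Then exactly one solution of \eqref{e:Szego} in $H^{1/2}_+$ satisfies
\[
\lim_{N\to\infty}\limsup_{t\to+\infty}\Bigl\|u(t)-\sum_{k\le N}v_k(t)\Bigr\|_{H^{1/2}}=0 .
\]
This solution satisfies the same relation as $t\to-\infty$.
\end{cor}

\subsection{Some comments}
The limits in (i) and (ii) are tails of convergent series. So the clusters account for all the energy, and the traveling ones account for all the mass. When the singular values are simple there are no concentrating clusters, and we recover the resolution into solitons and breathers of \cite{GG26}.

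The sum in (iv) ignores multiplicities. It is finite whenever $\Gamma_{u_0}$ is of trace class. By Peller's criterion \cite{Pe} this holds, for example, if $u_0=\Pi f$ with $f$ a Schwartz function.

\subsection{Proofs}
From now on $\Gamma$, $p$, $E_k$, $P_k$, $u_k$, $b_{jk}$ and $G_k$ are the objects of Section \ref{s:direct} for the function $u(t)$. The letter $M_k$ still refers to $u_0$, so in \eqref{e:system} it must be replaced by $M_k-s_k^2t$. Implicit constants do not depend on $t$.

\subsubsection{Limits in moving frames}
Fix $a\in\R\cup\{\infty\}$ and $c>0$, and put $\psi_t(y)=\phi_a^{-1}(ct+y)$. If $\gamma=(a,c)$ is a cluster, let $I=I_\gamma$ and $V(t,y)=U_\gamma(t,ct+y)$. Otherwise let $I=\varnothing$ and $V=0$.

\begin{lm}\label{l:frames}
Assume that $a=\infty$ or $\sum s_k<\infty$. Then
\[
u(t,\psi_t(y))-V(t,y)\to0,\qquad y\in\C_+ .
\]
The family $\{V(t)\}$ is precompact in $\cD$, and $\|V(t)\|_\cD^2=\sum_{k\in I}s_k^2$. If $a=\infty$, it is also precompact in $L^2_+$.
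\end{lm}

\begin{proof}
Let $z=\psi_t(y)$ and $m_k=M_k(z)-s_k^2t$. By \eqref{e:Laurent},
\begin{equation}\label{e:mk}
m_k\to\alpha_{k,a}y+\beta_{k,a}\quad(k\in I),\qquad m_k\to\infty\quad(k\notin I).
\end{equation}

Let $a=\infty$. The vectors $p_j$ are orthogonal, so for any numbers $|d_j|\le1$
\[
\Bigl|\sum_{j>N}d_ju_j(z)\Bigr|^2\le\frac1{2\im y}\sum_{j>N}\frac{s_j^2}{\alpha_{j,\infty}} .
\]
Thus the series for $u(t,z)$ and $G_k(z)$ converge uniformly in $t$, and $G_k(z)$ is bounded. By \eqref{e:system} and \eqref{e:mk}, $u_k(z)\to0$ for $k\notin I$. So the total contribution of such indices to each of these series is $o(1)$. The equations \eqref{e:system} with $k\in I$ now read
\[
Y_I\,(u_k(z))_{k\in I}=i\sigma_I(t)+o(1),
\]
and Lemma \ref{l:Phi}(i) gives the first claim.

Let $\sum s_k<\infty$. By Lemma \ref{l:Phi}(iii), deleting all indices $k>N$ changes $u$ and $V$ by at most $2\sum_{k>N}s_k$, uniformly in all variables. For finite data the claim follows from \eqref{e:mk} and Lemma \ref{l:Phi}(i),(ii).

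If $I$ is finite, the formula for $\|V\|_\cD$ is \eqref{e:norms}. If $I$ is infinite, the truncations of $V$ are bounded in $\cD$ and converge uniformly. So their Hankel operators converge to $\Gamma_V$ in norm, and $\Gamma_V$ has singular values $(s_k)_{k\in I}$. This gives the same formula.

Finally, $V$ depends on $t$ only through the point $(\sigma_k(t)/s_k)_{k\in I}$ of a compact torus. As a function on this torus it is continuous for each fixed $y$, and its norm in $\cD$ is constant. Hence it is continuous in norm. For finite $I$ the same argument works in $L^2_+$.
\end{proof}

\subsubsection{Uniform bounds}
Without summability the series above need not converge uniformly near the real line. The next lemma is a substitute. Let $L^2_\theta$ be the space $L^2$ with the weight $(1+\xi)^{2\theta}$.

\begin{lm}\label{l:uniform}
Fix $k$. For $0\le\theta<1/2$ the projection $P_k$ is bounded in $L^2_\theta$ uniformly in $t$. For $2\le r<\infty$ we have $\|G_k-1\|_{L^r(\R)}\lesssim1$.
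\end{lm}

\begin{proof}
Since $(1+\xi)/(1+\eta)\le(\xi+\eta)/\eta$, the squared Hilbert--Schmidt norm of $\Gamma$ in $L^2_\theta$ is at most
\[
\int_0^\infty|p(\tau)|^2\int_0^\tau(\tau/\eta)^{2\theta}\dd\eta\dd\tau=\frac{\|u_0\|_\cD^2}{1-2\theta}.
\]
So the trace norm of $\Gamma^2$ in $L^2_\theta$ is bounded uniformly in $t$. For any trace class operator $K$,
\[
\|(I-K)^{-1}\|\le e^{\|K\|_1}/|\det(I-K)|,
\]
see \cite[Section V.5]{GK}. Root vectors of $\Gamma^2$ in $L^2_\theta$ are also root vectors in $L^2$. Hence the determinant in $L^2_\theta$ satisfies
\[
|\det(I-\Gamma^2/\lambda)|\ge\prod_j\min\bigl(1,|1-s_j^2/\lambda|\bigr)^{\deg M_j}.
\]
The right side does not depend on $t$, and it is bounded away from $0$ on a small circle around $s_k^2$. So on this circle $(\Gamma^2-\lambda)^{-1}$ is uniformly bounded in $L^2_\theta$.

By Cauchy's formula the same holds for $P_k$ and for $R_k=\sum_{j\ne k}(s_j^2-s_k^2)^{-1}P_j$. Since $\Gamma p_j=\overline{\sigma_j(t)}\,p_j$,
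\[
\sum_jb_{jk}p_j=\frac{P_kp}{2\sigma_k(t)}+\bigl(\Gamma-\overline{\sigma_k(t)}\bigr)R_kp .
\]
The norm of $p$ in $L^2_{1/2}$ is conserved. So $G_k-1$ is bounded in $H^\theta(\R)$ for every $\theta<1/2$, and the Sobolev embedding finishes the proof.
\end{proof}

\subsubsection{Localization of the eigenfunctions}
On each arc of $\R\cup\{\infty\}$ between consecutive poles, the equation $M_k(x)=s_k^2t$ has exactly one root. Label this root by the right endpoint $a$ of the arc if $t\ge0$, and by the left endpoint if $t<0$. Denote it by $x_{k,a}$, and let $e_{k,a}\in E_k$ be the corresponding vector \eqref{e:basis}.

If $\gamma=(a,c)$ and $k\in I_\gamma$, then \eqref{e:Laurent} gives $\phi_a(x_{k,a})=ct+O(1)$. Hence
\begin{equation}\label{e:roots}
|x_{k,a}-x_\gamma|\lesssim\delta_\gamma,\qquad\delta_\gamma M_k'(x_{k,a})\ \text{has a finite positive limit}.
\end{equation}

\begin{lm}\label{l:local}
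Let $\gamma=(a,c)$, $k\in I_\gamma$ and $e=e_{k,a}$. Then for every $\eps>0$
\[
\int_{\C_+\setminus Q_\gamma^\eps(t)}|\check e|^4\dd^2z\to0 .
\]
\end{lm}

\begin{proof}
We first treat the region $|z-x_\gamma|\ge\delta_\gamma|t|^\eps$. Put $\rho=\delta_\gamma|t|^{\eps/2}$ and $J=(x_\gamma-\rho,x_\gamma+\rho)$. By \eqref{e:eigenfunction}, \eqref{e:roots}, Lemma \ref{l:uniform} and H\"older's inequality,
\[
\int_{\R\setminus J}|\check e|^2\dd x\lesssim\delta_\gamma\bigl(\rho^{-1}+\rho^{-1-2/r}\bigr)\lesssim|t|^{-\eps/2+4/r}.
\]
This tends to $0$ if $r$ is large. Write $\check e=\Pi(\one_J\check e)+\Pi(\one_{\R\setminus J}\check e)$. The second term tends to $0$ in $L^4(\C_+)$ by \eqref{e:Carleman}. The first term is a Cauchy integral over $J$, so in our region it is $O(\rho^{1/2}/|z-x_\gamma|)$. The integral of its fourth power over the region is $O(|t|^{-\eps})$.

It remains to treat the strip $\im z\le|t|^{-2-\eps}$. Let $n=\deg M_k$. Since $G_k-1$ is bounded in $L^2_+$, there are distinct points $z_1,\dots,z_n\in\C_+$ with $|G_k(z_l)|\ge1/2$ for all $t$. Let $a'$ run over the poles of $M_k$. By \eqref{e:roots} the matrix
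\[
\Bigl(\frac{t}{M_k'(x_{k,a'})^{1/2}(z_l-x_{k,a'})}\Bigr)_{l,a'}
\]
has limits as $t\to\pm\infty$. Up to non-zero factors, their columns are $(1/(z_l-a'))_l$ for finite $a'$, and $(1)_l$ for $a'=\infty$. These limits are invertible, because a non-zero rational function of degree less than $n$ cannot have $n$ zeros.

By \eqref{e:eigenfunction}, the map $E_k\ni f\mapsto(\check f(z_l))_l\in\C^n$ therefore has an inverse of norm $O(|t|)$. The same is true of its adjoint, which is $(d_l)\mapsto\sum_ld_lP_kg_l$ with $g_l(\xi)=e^{-i\bar z_l\xi}$. So $e=\sum_ld_lP_kg_l$ with $|d_l|\lesssim|t|$. By Lemma \ref{l:uniform}, $\|e\|_{L^2_\theta}\lesssim|t|$ for all $\theta<1/2$.

For $1/4\le\theta<1/2$ the Sobolev embedding and interpolation now give, uniformly in $y>0$,
\[
\int_\R|\check e(x+iy)|^4\dd x\lesssim\|e\|_{L^2_{1/4}}^4\le\|e\|_{L^2_\theta}^{1/\theta}\lesssim|t|^{1/\theta}.
\]
So the integral over the strip is $O(|t|^{1/\theta-2-\eps})$. This tends to $0$ for $\theta$ close to $1/2$.
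\end{proof}

\subsubsection{Proof of Theorem \ref{t:main}}
\emph{Step 1: an exact decomposition.} The vectors $e_{k,a}$ form an orthonormal basis of $\overline{\Ran}\,\Gamma$, and $\Gamma e_{k,a}=\sigma_k(t)e_{k,a}$. So the kernel $p(\xi+\eta)$ of $\Gamma$ is the orthogonal sum of the kernels
\[
K_\gamma=\sum_{k\in I_\gamma}\sigma_k(t)\,e_{k,a}\otimes e_{k,a},\qquad\gamma=(a,c),\qquad\|K_\gamma\|^2=\cE_\gamma .
\]
Put $Z_\gamma=\cP K_\gamma\in\cD$. Then
\begin{equation}\label{e:Z}
u(t)=\sum_\gamma Z_\gamma,\qquad Z_\gamma'=i\sum_{k\in I_\gamma}\sigma_k(t)\,\check e_{k,a}^{\,2},\qquad\la u(t),Z_\gamma\ra_\cD=\cE_\gamma .
\end{equation}
Since $\cP$ is a contraction, the two series converge uniformly in $t$, in $\cD$ and in $L^2(\C_+)$ respectively. By Lemma \ref{l:local}, each $Z_\gamma$ satisfies \eqref{e:conc}.

For $\gamma\ne\gamma'$ the sets $Q_\gamma^{1/2}(t)$ and $Q_{\gamma'}^{1/2}(t)$ are disjoint when $|t|$ is large. Hence $\la Z_\gamma,Z_{\gamma'}\ra_\cD\to0$. Now \eqref{e:Z} gives $\|Z_\gamma\|_\cD^2\to\cE_\gamma$, and (i) follows with $Z_\gamma$ in place of $W_\gamma$. Since $\cP$ is an orthogonal projection, we also get
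\begin{equation}\label{e:almostHankel}
\|K_\gamma-\cP K_\gamma\|^2=\cE_\gamma-\|Z_\gamma\|_\cD^2\to0 .
\end{equation}
So the singular values of $\Gamma_{Z_\gamma}$ converge in $\ell^2$ to $(s_k)_{k\in I_\gamma}$.

This convergence, statement (i) and \eqref{e:conc} all survive if $Z_\gamma$ is changed by $o(1)$ in $\cD$. It remains to find $W_\gamma=Z_\gamma+o(1)$ of the required form.

\emph{Step 2: explicit profiles.} Let $\gamma=(a,c)$, and assume that $a=\infty$ or $\sum s_k<\infty$. Put
\[
W_\gamma(t)=U_\gamma(t)\circ\phi_a=V(t)\circ\psi_t^{-1}.
\]
Composition with $\psi_t$ is unitary in $\cD$. By Lemma \ref{l:frames}, $u(t)\circ\psi_t-V(t)\to0$ weakly in $\cD$, and $\{V(t)\}$ is precompact. Hence
\[
\la u(t),W_\gamma\ra_\cD\to\cE_\gamma=\|W_\gamma\|_\cD^2 .
\]
For large $|t|$ the map $\psi_t$ sends any given compact subset of $\C_+$ into $Q_\gamma^\eps(t)$. By precompactness, $W_\gamma$ satisfies \eqref{e:conc}. So $\la Z_{\gamma'},W_\gamma\ra_\cD\to0$ for $\gamma'\ne\gamma$, and \eqref{e:Z} gives $\la Z_\gamma,W_\gamma\ra_\cD\to\cE_\gamma$. Therefore $\|Z_\gamma-W_\gamma\|_\cD\to0$. This proves (iv) and the first claim of (ii).

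For traveling clusters, Lemma \ref{l:frames} gives in the same way $\la u(t),U_\gamma(t)\ra_{L^2(\R)}\to\|U_\gamma(0)\|^2_{L^2(\R)}$. Different traveling clusters have different speeds, so the functions $U_\gamma(t)$ are asymptotically orthogonal in $L^2(\R)$. By \eqref{e:norms} their squared norms add up to $\|u_0\|^2_{L^2(\R)}$. Expanding the square, we get the second claim of (ii).

\emph{Step 3: the other clusters.} Let $\gamma$ be concentrating, with $\sum s_k=\infty$. If $I_\gamma$ is infinite, take $W_\gamma=Z_\gamma$.

Let $I_\gamma$ have $n$ elements. By \eqref{e:almostHankel} the $(n+1)$-st singular value of $\Gamma_{Z_\gamma}$ tends to $0$. The theorems of Adamyan--Arov--Krein and Kronecker give rational functions $W_\gamma$ of degree at most $n$ with $\|\Gamma_{W_\gamma}-\Gamma_{Z_\gamma}\|\to0$. The difference between $\Gamma_{W_\gamma}$ and the operator with kernel $K_\gamma$ then tends to $0$ in norm. It has rank at most $2n$, so it tends to $0$ in the Hilbert--Schmidt norm. Hence $\|W_\gamma-Z_\gamma\|_\cD\to0$, and the degree of $W_\gamma$ equals $n$ for large $|t|$.

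If $I_\gamma=\{k\}$, multiply $W_\gamma$ by a factor tending to $1$ so that $\|W_\gamma\|_\cD=s_k$. Then it has the form stated in (iii), as does the profile of Step 2. A fixed portion of the Dirichlet integral of such a function comes from the disc $|z-\zeta|<\frac12\im\zeta$. By \eqref{e:conc} this disc meets $Q_\gamma^{\eps/2}(t)$ for large $|t|$, and so $\zeta\in Q_\gamma^\eps(t)$.\hfill\qed

\subsubsection{Proof of Proposition \ref{p:sharp}}
Split $\{2,3,\dots\}$ into consecutive finite blocks $J_n$ with $\sum_{k\in J_n}s_k\ge n$. We will choose $t_n\in2\pi s_1^{-2}\mathbb N$ and take the data
\[
\sigma_1=s_1,\quad M_1(z)=z-\frac1z;\qquad\sigma_k=s_ke^{is_k^2t_n},\quad M_k(z)=z+s_k^2t_n\quad(k\in J_n).
\]
By Theorem \ref{t:ISP} they define $u_0\in H^{1/2}_+$. The only concentrating cluster is $\gamma=(0,s_1^2)$, and $V(t,y)=i\sigma_1(t)/(y+i/2)$. The reproducing formula of the Bergman space gives $\la F,(y+i/2)^{-1}\ra_\cD=F'(i/2)$. So it suffices to arrange that
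\begin{equation}\label{e:goal}
(u(t_n)\circ\psi_{t_n})'(i/2)\to0 .
\end{equation}

Consider the indices $\{1\}\cup J_n$ with $\sigma_k=s_k$, $m_1=y$, and $m_k=0$ for $k\in J_n$. Then $b=(1/(s_j+s_k))$ is a positive definite Cauchy matrix, and
\[
Y=i\diag(s)\bigl(b-iys_1^{-1}\mathbf e_1\mathbf e_1^*\bigr),
\]
where $\mathbf e_1$ is the first coordinate vector. This matrix is invertible for $y\in\C_+$. Let $\Phi_n(y)$ be the value given by \eqref{e:Phi}. Taking the Schur complement of the block $b_{J_n}$, we find
\[
\Phi_n(y)=\mathrm{const}+\frac{r_n^2}{D_n-iy/s_1},\qquad D_n>0,\qquad r_n=1-\sum_{k\in J_n}\frac{w_k}{s_1+s_k},
\]
where $w=b_{J_n}^{-1}\one$. The rational function $1-\sum_kw_k/(s+s_k)$ vanishes at $s=s_j$ for all $j\in J_n$, so it equals $\prod_k(s-s_k)/(s+s_k)$. Thus
\[
0<r_n=\prod_{k\in J_n}\frac{s_1-s_k}{s_1+s_k}\le e^{-n/s_1},
\]
and $\Phi_n'(i/2)\to0$.

Let $u^{[n]}$ be the solution whose data have the indices $\{1\}\cup J_1\cup\dots\cup J_n$. Suppose that $t_1,\dots,t_{n-1}$ are chosen, and let $t_n\to\infty$. Lemma \ref{l:Phi} gives two limits, both uniform in the disc $|y-i/2|\le1/4$.

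First, $u^{[n]}(t_n,\psi_{t_n}(y))\to\Phi_n(y)$. Indeed, here $m_1\to y$, $m_k\to0$ for $k\in J_n$, and the other $m_k$ tend to $\infty$. Second, for $l<n$ we have $u^{[n]}(t_l,\psi_{t_l}(y))\to u^{[n-1]}(t_l,\psi_{t_l}(y))$, because here $m_k\to\infty$ for $k\in J_n$.

Choose $t_n>n$ so that all these errors are below $2^{-n}$. Since $u^{[n]}\to u$ pointwise, we get $|u(t_n,\psi_{t_n}(y))-\Phi_n(y)|\le2^{1-n}$ in the disc. Cauchy's estimate gives \eqref{e:goal}.\hfill\qed

\subsubsection{Proof of Corollary \ref{c:growth}}
Take a concentrating cluster $\gamma$. We know that $\la u(t),W_\gamma\ra_\cD\to\cE_\gamma$ and $\|W_\gamma\|^2_\cD\to\cE_\gamma$. By \eqref{e:conc} and the Cauchy--Schwarz inequality, for large $|t|$
\[
\frac{\cE_\gamma}2\le\frac1\pi\int_{0<\im z<\eta}|\partial_zu(t,z)|^2\dd^2z=\int_0^\infty\xi|p(\xi)|^2(1-e^{-2\eta\xi})\dd\xi
\]
with $\eta=|t|^{-2+\eps}$. If $\sum s_k<\infty$, precompactness of $\{V(t)\}$ lets us take for $\eta$ a large constant multiple of $t^{-2}$.

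For a small fixed $\rho>0$, the range $\xi<\rho/\eta$ contributes at most $2\rho\|u_0\|_\cD^2\le\cE_\gamma/4$. Hence
\[
\int_0^\infty\xi^{2\nu}|p|^2\dd\xi\ge(\rho/\eta)^{2\nu-1}\cE_\gamma/4 .
\]
Since $\eps$ is arbitrary, both bounds follow.\hfill\qed

\subsubsection{Proof of Corollary \ref{c:wave}}
The sequence $(\sigma_k,\alpha_kz+\beta_k)$ is admissible and defines $u_0\in H^{1/2}_+$. Its clusters are all traveling, with profiles $v_k$. Theorem \ref{t:main} gives the required asymptotics in both directions of time.

Let $u$ be any solution with these asymptotics as $t\to+\infty$. Fix $c>0$, and let $v$ be the soliton $v_k$ of speed $c$, or $0$ if there is none. Then $u(t,ct+y)-v(t,ct+y)\to0$ for $y\in\C_+$. By Lemma \ref{l:frames} with $a=\infty$, $V(t,y)-v(t,ct+y)\to0$. This difference is almost periodic in $t$, so it vanishes identically.

Thus the traveling profiles of $u$ are exactly the $v_k$. By Theorem \ref{t:ISP} this determines the numbers $\sigma_k$, $\alpha_{k,\infty}$ and $\beta_{k,\infty}$ of $u$. The $v_k$ are asymptotically orthogonal in $\cD$, so $\|u\|_\cD^2=\sum s_k^2$. By \eqref{e:norms} every $M_k$ has degree $1$. So the spectral data of $u$ are determined.\hfill\qed

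\section{Relation to previous work}

\subsection{Finite rank and simple spectrum}
For finite data, Theorems \ref{t:ISP} and \ref{t:flow} are due to G\'erard and Pushnitski \cite{GP1}, in a different normalization. The generic finite case goes back to Pocovnicu \cite{Po2}. One passes to the language of inner functions by the formula
\[
\theta_k=\frac{M_k-i/2}{M_k+i/2}.
\]
This is a finite Blaschke product. Up to normalization, the spectral measure of $(A_k,q_k)$ is one of its Clark measures, and the flow moves through the family of these measures.

The solution with the one-term data $(\sigma,M)$ is
\[
u(t,z)=\frac{i\sigma e^{-i|\sigma|^2t}}{M(z)-|\sigma|^2t+i/2}.
\]
For $\deg M=2$ it splits into one soliton and one bubble of width comparable to $t^{-2}$. This is the mechanism of Pocovnicu's example. Linear growth of the $H^1$ norm was proved in \cite{GP1} for a class of rational data with a multiple singular value. Corollary \ref{c:growth} shows that a multiple singular value forces growth for all data.

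The resolution into solitons and breathers for simple singular values is the theorem of \cite{GG26}. What Theorem \ref{t:main} adds is the removal of that assumption, together with the description of the concentrating part.

\subsection{The dynamical system approach}
Realizing Hankel operators by linear systems built from Lyapunov equations goes back to the theory of balanced realizations, see \cite{Ob,GCP}. It was applied to inverse spectral problems in \cite{MPT}, and to positive Hankel operators on the half-line in \cite{PT}. In this language $u^N$ is the balanced truncation of $u$, and Lemma \ref{l:Phi}(iii) is a form of the error bound of Enns and Glover \cite{En,Gl}.

The isometry $\cV$ and the proof of Lemma \ref{l:stable} are continuous time versions of the arguments of \cite{LT}. Lemmas \ref{l:Lyapunov} and \ref{l:intertwine} are the additional steps that an unbounded generator requires.

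The Cayley transform does not reduce Theorem \ref{t:ISP} to the results of \cite{GG17,LT}. The data used there are attached to an interior point of the disc and involve two interlacing sequences of singular values. Ours are attached to the boundary point $\infty$, which is what makes their evolution under \eqref{e:Szego} linear.

\section{Appendix: proof of Lemma \ref{l:Phi}}

Put $\kappa=(\sigma_jb_{jk})$ and $\Lambda=\diag(|\sigma_k|^2)$. By \eqref{e:b-id} and \eqref{e:b},
\[
\kappa+\kappa^*=\one\one^*,\qquad\kappa\Lambda+\Lambda\kappa^*=\sigma\sigma^* .
\]
Hence for all $w\in\C^n$
\begin{equation}\label{e:two}
\im\la Yw,w\ra=\sum_k|w_k|^2\im m_k+\tfrac12|\la w,\one\ra|^2,\qquad\im\la Yw,\Lambda^{-1}w\ra\ge\tfrac12|\la\sigma,\Lambda^{-1}w\ra|^2 .
\end{equation}
The first relation gives (i).

For (ii), let $Yw=\sigma$, and split $w$ into $w_I$ and the remaining part $\tilde w$. The matrix $\kappa$ stays bounded. The equations with $k\notin I$ give $|\tilde w|\le o(1)(1+|w|)$, and those with $k\in I$ give $|w_I-Y_I^{-1}\sigma_I|\lesssim|\tilde w|$. So $w$ is bounded, $\tilde w\to0$, and $w_I-Y_I^{-1}\sigma_I\to0$.

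For (iii), again let $Yw=\sigma$. Let $w'$ solve the system with the last index deleted, and extend it by $w'_n=0$. Then $Yw'=\sigma+r\mathbf e_n$ for some $r\in\C$. The first relation in \eqref{e:two}, applied to $w-w'$, gives
\[
\tfrac12|\la w-w',\one\ra|^2\le-\im(r\bar w_n).
\]
Put $\tau=\la\sigma,\Lambda^{-1}(w+w')\ra$. The second relation, applied to $w+w'$, gives
\[
-|\sigma_n|^{-2}\im(r\bar w_n)\le2\im\tau-\tfrac12|\tau|^2\le2 .
\]
Therefore $|\la w-w',\one\ra|\le2|\sigma_n|$.\hfill\qed

\end{document}
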